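\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cutoff and the limit profile of the switch chain\\ for regular directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
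\maketitle

\begin{abstract}
Greenhill proved that the switch chain on $d$-regular directed graphs with $n$
vertices mixes in polynomial time. We find the order of the mixing time for
every $d$, which is $dn\log n$ when $d\le n/2$, and show that there is always
cutoff. When $d/n$ is bounded away from $0$ and $1$ we determine the limit
profile from every starting digraph. After $\frac{dn}{2(1-d/n)}(\log n+c)$ steps
the distance to the uniform distribution is $2\Phi(\kappa e^{-c}/2)-1+o(1)$,
where $\kappa\in[2^{-1/2},1]$ is an explicit function of the singular values of
the starting digraph. The slowest starting points are the quasirandom ones. The
proof combines a Harnack inequality for the law of the chain with a gradient
estimate that has the optimal rate.
\end{abstract}

\section{Introduction}

Random directed graphs with prescribed degrees are used as null models for
networks, and they are usually generated by repeatedly rewiring a given digraph.
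We ask how much rewiring is needed when the digraph is regular.

Let $\Omega=\Omega_{n,d}$ be the set of digraphs on $\{1,\dots,n\}$, without loops
or multiple arcs, in which every in-degree and out-degree is $d$. A step of the
\emph{switch chain} picks a uniformly random pair of distinct arcs
$(i,j),(k,l)$. It replaces them by $(i,l),(k,j)$ if $i,j,k,l$ are distinct and
neither new arc is already present, and otherwise does nothing. The transition
matrix $P$ is symmetric, so the uniform distribution $\pi$ is stationary.
Greenhill~\cite{G} showed that for $n\ge4$ the chain is ergodic, with mixing time
\begin{equation}\label{greenhill}
\tau(\eps)\le 50\,d^{25}n^9\bigl(dn\log(dn)+\log\eps^{-1}\bigr).
\end{equation}
Our first result replaces this by the correct order. Put
\[
d_*=\min\{d,\,n-1-d\},\qquad T=\binom{dn}{2}\Big/\bigl(d_*(n-d_*)\bigr).
\]
Thus $T\sim dn/(2(1-d/n))$, unless $d$ is within a constant of $n$.

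\begin{theorem}\label{main}
Let $n\ge4$ and $1\le d\le n-2$.
\begin{enumerate}
\item There is an absolute constant $C$, and for each $\eps\in(0,1)$ a constant
$C_\eps$, such that
\[ T(\log n-C_\eps)\le\tau(\eps)\le C\,T(\log n+\log\eps^{-1}). \]
\item For every sequence $d=d(n)$ the chain has cutoff. That is,
$\tau(\eps)/\tau(1-\eps)\to1$ for each $\eps\in(0,1)$.
\end{enumerate}
\end{theorem}

Our principal result describes the transition exactly for all linear degrees. We
identify a digraph with its adjacency matrix, and write $J$ for the all-ones
matrix and $\Phi$ for the standard normal distribution function. For
$x\in\Omega$ let $\xi_1,\dots,\xi_n$ be the singular values of
$(x-\frac dnJ)/\sqrt{d(n-d)}$, and define
\[ \kappa(x)=\Bigl(\sum_i\frac{\xi_i^2}{1+\xi_i^2}\Bigr)^{1/2}. \]
Since $\sum_i\xi_i^2=1$, we have $2^{-1/2}\le\kappa(x)\le1$.

\begin{theorem}\label{profile}
Fix $\delta>0$ and $c\in\mathbb R$. Let $\delta n\le d\le(1-\delta)n$ and
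$t=\lfloor T(\log n+c)\rfloor$. Then, uniformly over $x\in\Omega$,
\[ \dtv(P^t_x,\pi)=2\Phi\bigl(\tfrac12\kappa(x)e^{-c}\bigr)-1+o(1). \]
In particular, for each $\eps\in(0,1)$,
\[ \tau(\eps)=\frac{dn}{2(1-d/n)}\Bigl(\log n-\log\bigl(2\Phi^{-1}(\tfrac{1+\eps}2)\bigr)+o(1)\Bigr). \]
\end{theorem}

When $d_*=o(n)$ we expect that $\tau(\eps)\sim T\log n$ still holds. We have not
proved this: in that range we obtain cutoff and the lower bound, but the upper
bound only up to a constant factor.

The bound \eqref{greenhill} was proved by extending the multicommodity flow of
Cooper, Dyer and Greenhill~\cite{CDG}. Polynomial bounds of large degree have
since been found for many irregular directed degree
sequences~\cite{EGMMSS,GG,GS}. More precise results are known for related chains.
For regular bipartite graphs, Tikhomirov and Youssef~\cite{TY1,TY2} obtained
relaxation time $O(dn)$ when $3\le d\le n^c$, and mixing time of order $n\log n$
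when $d$ is fixed. Robertson~\cite{R} proved the bound $O(\Delta^2m\log m)$ for
undirected graphs with $m$ edges and maximum degree $\Delta$, when
$m\ge C\Delta^8$. Fu, Qin and Wang~\cite{FQW} proved rapid mixing for all
bipartite degree sequences, and the undirected analogue has been announced
in~\cite{OAI}. Kortchemski, Bu\v si\'c and Massouli\'e~\cite{KBM} proved cutoff
for a projection, of bounded dimension, of a switch chain on matchings. Cutoff
and the limit profile for random transpositions are due to Diaconis and
Shahshahani~\cite{DS} and Teyssier~\cite{T}. We know of no earlier limit profile
for a switch chain on dense simple graphs, directed or not.

We use the calculus of Bakry and \'Emery~\cite{BE}, which was applied to random
transpositions in~\cite{KKRT}. The lower bound is a variant of Wilson's
method~\cite{W}. For $d_*=o(n)$ we deduce cutoff by the varentropy method of
Salez~\cite{S}, in the differential form of Pedrotti and Salez~\cite{PS}. The
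passage to discrete time in Theorem~\ref{main} follows Basu, Hermon and
Peres~\cite{BHP}.

Section~\ref{s:chain} reduces both theorems to four propositions about a
continuous-time chain. These are proved in
Sections~\ref{s:lower}--\ref{s:profile}, and Section~\ref{s:example} gives an
example.

\subsection{Markov chain definitions}

Write $P^t_x$ for the law of the chain after $t$ steps from $x$, and
$\Delta(t)=\max_x\dtv(P_x^t,\pi)$. Then $\tau(\eps)=\min\{t:\Delta(t)\le\eps\}$.
See~\cite{LP} for standard facts.

Let $L$ be a symmetric Markov generator on $\Omega$ and $S_u=e^{uL}$. Let $X_u$
be the corresponding chain started at $x$, let $\mu_u$ be its law, and put
$D(u)=\max_x\dtv(\mu_u,\pi)$. Define
\[ \Gamma(f,g)=\tfrac12\bigl(L(fg)-fLg-gLf\bigr),\quad \Gamma(f)=\Gamma(f,f),\quad
\Gamma_2(f)=\tfrac12L\Gamma(f)-\Gamma(f,Lf).\]
Given $f$ and a final time $s$, we always write $f_u=S_{s-u}f$ and
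$G(u)=\mu_u(\Gamma(f_u))$. For $0\le u\le s$,
\begin{equation}\label{calculus}
G'(u)=2\mu_u(\Gamma_2(f_u)),\qquad \Var_{\mu_s}f=2\int_0^sG(v)\,dv,\qquad
\frac{d}{ds}\mu_s(f)=\mu_u(Lf_u).
\end{equation}

We quote two inequalities. Starr's maximal inequality~\cite{St} states that
$\|\sup_{j\ge0}|P^{2j}g|\|_2\le2\|g\|_2$ in $L^2(\pi)$. Next, let $Z$ be a
function of independent random variables, and let $Z^{(i)}$ be its value when the
$i$th variable is replaced by an independent copy. By~\cite[Theorem 2]{BBLM},
for each integer $r\ge2$,
\begin{equation}\label{bblm}
\|Z-\E Z\|_r\le C_r\Bigl\|\Bigl(\sum_i(Z-Z^{(i)})^2\Bigr)^{1/2}\Bigr\|_r .
\end{equation}

\section{The switch chain}\label{s:chain}

A \emph{cell} is a pair $(i,j)$ with $i\ne j$, and a \emph{line} is a row or a
column. The index of a line is its \emph{label}. Consider the bipartite graph
whose vertices are the lines and whose edges are the cells. A \emph{cycle} is a
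matrix whose entries are alternately $1$ and $-1$ along a cycle of this graph,
and zero elsewhere. It is \emph{valid} at $y\in\Omega$ if adding it to $y$ gives
an element of $\Omega$. A \emph{switch} is a cycle of length four, that is, a
matrix
\[ \sigma(i,k;j,l)=(e_i-e_k)(e_j-e_l)^T\qquad(i,j,k,l\text{ distinct}). \]
Its four cells form a \emph{rectangle}. We write $\sigma\sim\tau$ if two switches
share a cell.

Let $\lambda=d_*(n-d_*)$, and define
\[ Lf(y)=\lambda^{-1}\sum_{\sigma\text{ valid at }y}\nabla_\sigma f(y),\qquad
\nabla_\sigma f(y)=f(y+\sigma)-f(y). \]
Then $P=I+L/T$. Complementation $y\mapsto J-I-y$ identifies the generators $L$
for degrees $d$ and $n-1-d$. So, except when discussing $P$, we assume that
$d=d_*$, and put
\[ p=d/n,\qquad q=1-p,\qquad N=dn,\qquad B=B(y)=y-pJ. \]
We also assume that $n$ is large. Note that $\lambda=n^2pq=\|B\|_F^2\ge N/2$ and
that the total jump rate is at most $N^2/(2\lambda)\le N$. An arc lies in at most
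$N$ valid switches, and any other cell in at most $d^2$. For matrices,
$\|\cdot\|_\op$ and $\|\cdot\|_F$ are the operator and Frobenius norms, and
$\|M\|_4^4=\tr((MM^T)^2)$.

\begin{lemma}\label{chords}
Suppose that a valid cycle is dissected into quadrilaterals by non-crossing
chords, each of which is a cell. Then it can be performed by switching once on
each quadrilateral, in some order.
\end{lemma}

\begin{proof}
A chord splits the cycle into two cycles with opposite signs on the chord. One of
them is valid now and the other is valid afterwards. Use induction.
\end{proof}

\begin{lemma}\label{drift}
\begin{enumerate}
\item We have $LB=-B-\lambda^{-1}BB^TB+\lambda^{-1}E$, where
$\sum|E_{ij}|\le4nd^2$ and $\max|E_{ij}|\le2d^2$. For $i\ne j$,
\[ E_{ij}=2d\,y_{ij}-(1-y_{ij})(y^2)_{ij}-y_{ij}(y^T+yy^T+y^Ty)_{ij}. \]
\item We have $L\|B\|_4^4\le-4\|B\|_4^4+Cnd^2$, and hence $\pi(\|B\|_4^4)\le Cnd^2$.
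\item For all $x$ and $u$, with probability $1-O(e^{-\sqrt n})$ we have
$\|B(X_u)\|_\op\le n(e^{-u}+n^{-1/8})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar y=J-I-y$. Counting valid switches through $(i,j)$ gives
$\lambda\,Ly_{ij}=\bar y_{ij}(y\bar y^Ty)_{ij}-y_{ij}(\bar yy^T\bar y)_{ij}$. Here
\[ y\bar y^Ty=d^2J-y^2-yy^Ty,\qquad
\bar yy^T\bar y=d(n-2-2d)J+y^T+yy^T+y^Ty+yy^Ty, \]
and $yy^Ty=BB^TB+(d^3/n)J$. This gives the formula for $i\neq j$. On the diagonal
$LB=0$, which forces $E_{ii}=(yy^Ty)_{ii}-d^2\in[-d^2,0]$. The bounds in (i) follow.

For a switch $\sigma=ab^T$ as above and any matrix $M$,
\begin{equation}\label{taylor}
\|M+\sigma\|_4^4-\|M\|_4^4=4\ip{MM^TM}{\sigma}+O\bigl(1+|M^Ta|^2+|Mb|^2\bigr).
\end{equation}
For $M=B$ the error is $O(d)$. Also $4\ip{K}{E-K}\le\|E\|_F^2\le8nd^4$ for every
matrix $K$. Taking $K=BB^TB$ proves (ii).

For (iii) let $Z_v=n^{-3}e^{-4(u-v)}\|B(X_v)\|_4^4$. This process has drift at most
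$Ce^{-4(u-v)}$. Its jumps have size at most $Cn^{-1}e^{-4(u-v)}$ and occur at rate
at most $n^2$. Hence $\E e^{Z_u}\le Ce^{Z_0}$. By Markov's inequality,
$\|B(X_u)\|_4^4\le e^{-4u}n^4+n^{7/2}$ with the stated probability.
\end{proof}

Let $\Hess(f)=\lambda^{-2}\sum_{\sigma\not\sim\tau}(\nabla_\sigma\nabla_\tau f)^2$,
summed over ordered pairs of valid switches. Let $o_\sigma(y)$ be the number of
switches $\tau\sim\sigma$ that are valid at $y$.

\begin{lemma}\label{bochner}
Write $v_\sigma=\nabla_\sigma f(y)$ for $\sigma$ valid at $y$. Then, at $y$,
\begin{align*}
\lambda^2\Gamma_2(f)={}&\tfrac14\lambda^2\Hess(f)+\tfrac12\sum_{\sigma\sim\tau}v_\sigma v_\tau
-\tfrac14\sum_\sigma\bigl(o_\sigma(y)+o_\sigma(y+\sigma)\bigr)v_\sigma^2\\
&+\tfrac14\sum_\sigma\ \sum_{\substack{\tau\sim\sigma\\ \text{valid at }y+\sigma}}
\bigl(f(y+\sigma+\tau)-f(y)-2v_\sigma\bigr)^2 .
\end{align*}
In particular $\Gamma_2(f)\ge\frac14\Hess(f)-12\,\Gamma(f)$.
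\end{lemma}

\begin{proof}
Let $\deg y$ be the number of switches valid at $y$. Expanding the definition
shows that $\lambda^2\Gamma_2(f)$ equals
\[ \tfrac14\sum_\sigma\sum_{\tau\text{ valid at }y+\sigma}\bigl(f(y+\sigma+\tau)-f(y)-2v_\sigma\bigr)^2
-\tfrac14\sum_\sigma\bigl(\deg y+\deg(y+\sigma)\bigr)v_\sigma^2+\tfrac12\Bigl(\sum_\sigma v_\sigma\Bigr)^2 .\]
If $\tau\not\sim\sigma$ then $\tau$ is valid at $y+\sigma$ exactly when it is valid
at $y$, and the first bracket is $\nabla_\sigma\nabla_\tau f+v_\tau-v_\sigma$.
Summing over both orders of such pairs gives the identity. The inequality follows
from $o_\sigma\le2N+2d^2\le6\lambda$.
\end{proof}

The theorems rest on the following four statements. In the last two, constants may
depend on $\delta$.

\begin{proposition}\label{p:lower}
For all $d$ and $s$ we have $D(s)\ge1-C(e^s/n)^{1/2}$.
\end{proposition}

\begin{proposition}\label{p:sparse}
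If $p\le1/600$ then $D(s)\le Cn^3e^{-s/8}$. If $p\to0$ then, for each $\eps>0$,
$D$ falls from $1-\eps$ to $\eps$ in time $o(\log n)$.
\end{proposition}

\begin{proposition}\label{p:dense}
If $p\ge\delta$ then $D(s)\le Cne^{-s}+n^{-10}$.
\end{proposition}

\begin{proposition}\label{p:profile}
If $p\ge\delta$ and $s=\log n+c$ with $c$ bounded then, uniformly in $x$,
\[ \dtv(\mu_s,\pi)=2\Phi(\tfrac12\kappa(x)e^{-c})-1+o(1). \]
Moreover, for each $\eps>0$ there is a constant $K$ such that
$\sum_y(\mu_s(y)-K\pi(y))_+\le\eps$ for large $n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
The law $\mu_s$ is that of the discrete chain after a Poisson number of steps with
mean $Ts$. As $T\ge n/4$, for $s=O(\log n)$ we have
\begin{equation}\label{conv1}
D(s)\le\Delta(\lfloor T(s-1)\rfloor)+o(1).
\end{equation}
With Proposition~\ref{p:lower} this proves the lower bound in (i).

The spectral gap $\gamma$ of $L$ satisfies $e^{-\gamma s}\le2D(s)$. So
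$\gamma\ge1/8$, by Propositions~\ref{p:sparse} and~\ref{p:dense}. The pair
$(i,j),(k,l)$ is rejected whenever $l$ is $i$ or an out-neighbour of $i$, so
$P(y,y)\ge(d^2+d-1)/(dn-1)\ge d/n$. Hence all nontrivial eigenvalues of $P$ have
modulus at most $1-1/(8T)$. We claim that for $s=O(\log n)$ and $n^{-2}\le\eps<1$,
\begin{equation}\label{conv2}
\Delta(t)\le D(s)+\eps\qquad\text{when }t\ge T(s+C\log(2/\eps)).
\end{equation}
Let $f$ be an indicator function minus its mean. By Starr's inequality there is
$k=O(T\log(2/\eps))$ such that the set $\{\sup_{j\ge k}|P^jf|\le\eps/3\}$ has
$\pi$-measure at least $1-\eps/3$. The discrete chain therefore visits this set
within $T(s+1)$ steps with probability at least $1-D(s)-2\eps/3$. The strong Markov
property gives $|P^tf|\le D(s)+\eps$ for $t\ge T(s+1)+k$, proving \eqref{conv2}.

Propositions~\ref{p:sparse} and~\ref{p:dense} now give $\Delta(t)\le1/(2n)$ for some
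$t=O(T\log n)$. Then $\Delta(kt)\le n^{-k}$, which proves the upper bound in (i). The
finitely many small $n$ are absorbed in the constants. For (ii) we may assume that
$d_*/n$ converges. By Propositions~\ref{p:lower}--\ref{p:dense}, $D$ falls from
$1-\eps$ to $\eps$ in time $o(\log n)$. Now use \eqref{conv1} and \eqref{conv2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{profile}]
Complementation changes $x-\frac dnJ$, up to sign, by a matrix of Frobenius norm
$O(\sqrt n)$. So it changes $\kappa$ by $o(1)$, and by Proposition~\ref{p:profile} it
suffices to show that $\dtv(P_x^t,\mu_{t/T})\to0$.

Write $P=\delta I+(1-\delta)P'$ with $P'$ stochastic. The binomial distribution with
parameters $(m,1-\delta)$ is at most $C$ times the Poisson distribution with the same
mean, pointwise. Hence $P_x^m\le C\mu_{m/T}$. Take $k=\lfloor T\rfloor$ and $m=t-k$. By
Proposition~\ref{p:profile}, $P^m_x$ is the sum of a measure bounded by $CK\pi$ and a
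measure of mass at most $C\eps$. Every eigenvalue $\theta$ of $P$ lies in
$[-1+2\delta,1]$, so $|\theta^{k+j}-\theta^k|=O(T^{-1/3})$ for $|j|\le T^{2/3}$.
Therefore $\dtv(P_x^{t+j},P_x^t)\le C\eps+o(1)$ for these $j$. A Poisson variable with
mean $t$ is within $T^{2/3}$ of $t$ with probability $1-o(1)$, which proves the first
statement. The second follows because $\max_x\kappa(x)\to1$, by
Lemma~\ref{drift}(ii).
\end{proof}

Most of the work goes into Propositions~\ref{p:dense} and~\ref{p:profile}. The steps
are as follows.
\begin{itemize}
\item After a bounded time, one switch changes $\mu_u$ by a factor of at most
$n^{o(1)}$, outside a set of very small measure (Lemma~\ref{harnack}).
\item Near a typical digraph, any function differs from a linear function by an amount
controlled by its second differences, with a gain of a power of $n$
(Lemma~\ref{linear}). This gain outweighs the loss of $n^{o(1)}$.
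\item Linear functions decay at rate $1$. It follows that all gradients do
(Proposition~\ref{decay}).
\item The rescaled gradient of $f_u$ is then nearly a martingale. This leads to a
differential equation for $\mu_s$, which is solved by exponential tilts of $\pi$
(Lemma~\ref{ode}).
\end{itemize}

\section{The lower bound}\label{s:lower}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Let $X_0$ have law $\pi$, and let $\ell_u=\ip{B(X_0)}{B(X_u)}$. Then $\ell_0=\lambda$,
and $X_0$ and $X_u$ have $\ell_u+d^2$ common arcs. By Lemma~\ref{drift}(i),
\[ \ell_s=\lambda e^{-s}+\int_0^se^{u-s}r_u\,du+\int_0^se^{u-s}\,dM_u, \]
where $M$ is a martingale and
$\lambda|r_u|\le\|B(X_0)\|_4\|B(X_u)\|_4^3+4nd^2$. So $\E|r_u|\le Cd$ by
Lemma~\ref{drift}(ii), and $\E\ell_u\le\lambda e^{-u}+Cd$. Counting valid switches
through the arcs of $X_0$ shows that the predictable quadratic variation of $M$ grows
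at rate at most
\[ 4\lambda^{-1}\bigl((\ell_u+d^2)N+Nd^2\bigr)\le8(\ell_u+2d^2). \]
With $a=\lambda e^{-s}\ge\frac12dne^{-s}$ we obtain $\E|\ell_s-a|\le C(d+\sqrt a)$.
Letting $s\to\infty$ gives $\E|\ip{B(X)}{B(X')}|\le Cd$ for independent uniform $X,X'$.
The event that the inner product exceeds $a/2$ therefore shows that the laws of
$(X_0,X_s)$ and $(X,X')$ are at distance at least $1-C(d/a+a^{-1/2})$. This distance is
at most $D(s)$.
\end{proof}

\section{Sparse digraphs}\label{s:sparse}

In this section we prove Proposition~\ref{p:sparse}, so $p\le1/600$.

\begin{lemma}\label{curv}
We have $\Gamma_2(f)\ge\frac14\Gamma(f)-\frac1{3N}(Lf)^2$ and
$\Gamma_2(f)\ge-100p\,\Gamma(f)$.
\end{lemma}

\begin{proof}
Call two arcs $a,b$ of $y$ \emph{compatible} if they are removed by a valid switch
$\sigma$, and then put $v_{ab}=\nabla_\sigma f(y)$. Otherwise put $v_{ab}=0$. Each arc
is incompatible with at most $4d^2$ arcs, including itself. Let
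\[ \Sigma=\sum_\sigma v_\sigma^2=2\lambda\Gamma(f),\qquad R=\sum_a\Bigl(\sum_bv_{ab}\Bigr)^2. \]
We bound the last three terms in Lemma~\ref{bochner}. Pairs of switches that share an
arc contribute $R-\Sigma$ to $\sum_{\sigma\sim\tau}v_\sigma v_\tau$, and the other pairs
contribute at least $-2d^2\Sigma$. The next term is at least $-(N+d^2)\Sigma$.

If $a,b,c$ are pairwise compatible, then each of the two cyclic shifts of their heads
can be performed by two switches, starting with any of $ab$, $bc$, $ac$. Minimising over
the value of $f$ after each shift shows that the last term is at least
$\frac23\sum_a\sum_{\{b,c\}}(v_{ab}-v_{ac})^2$, summed over compatible triples. Without
the compatibility condition this double sum would be $2N\Sigma-R$. The extra terms add
up to at most $32d^2\Sigma$. Altogether,
\[ \lambda^2\Gamma_2(f)\ge\tfrac13N\Sigma-\tfrac16R-25d^2\Sigma. \]
Projecting the symmetric matrix $(v_{ab})$ onto matrices of the form $(w_a+w_b)$ gives
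$2\Sigma\ge2R/N-(2\lambda Lf)^2/N^2$. Hence
\[ \Gamma_2(f)\ge\frac N\lambda\Bigl(\frac13-50p\Bigr)\Gamma(f)-\frac{(Lf)^2}{3N}. \]
Both claims follow, since $1\le N/\lambda\le2$ and $(Lf)^2\le(N^2/\lambda)\Gamma(f)$.
\end{proof}

\begin{lemma}\label{Lr}
Suppose that $|f|\le1$, that $t\ge1$, and that $r$ is an integer with $1\le r\le N/2$.
Then $\|S_tf-\pi(f)\|_{2r}\le C\sqrt r\,e^{-t/8}$, where the norm is taken under $\pi$.
\end{lemma}

\begin{proof}
Let $g=S_tf-\pi(f)$, and put $\Gamma=\Gamma(g)$, $w=\Gamma^{r-1}$, $F=\pi(\Gamma^r)$ and
$\mathcal D=\pi(\Gamma(w,\Gamma))\ge0$. Differentiating in $t$, and using reversibility,
\[ \frac{F'}r=2\pi(w\Gamma(g,Lg))=-\mathcal D-2\pi(w\Gamma_2(g)),\qquad
\pi(w(Lg)^2)=-\frac{F'}{2r}-\pi(Lg\cdot\Gamma(g,w)). \]
To bound the last term, orient each adjacent pair $y,y'$ so that $\Gamma(y)\ge\Gamma(y')$.
At both ends $|Lg|\le\sqrt{2N\Gamma(y)}$, and
$\Gamma(y)(w(y)-w(y'))\le r\,w(y)(\Gamma(y)-\Gamma(y'))$. The Cauchy--Schwarz inequality
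gives
\[ |\pi(Lg\cdot\Gamma(g,w))|\le(2F)^{1/2}(2Nr\mathcal D)^{1/2}. \]
By Lemma~\ref{curv},
\[ \Bigl(1+\frac1{3N}\Bigr)\frac{F'}r\le-\mathcal D-\frac F2+\frac43\sqrt{\frac{rF\mathcal D}N}
\le-\Bigl(\frac12-\frac{4r}{9N}\Bigr)F. \]
Thus $F'\le-rF/4$. The second bound of Lemma~\ref{curv} and \eqref{calculus} give
$\Gamma(S_1f)\le C$ pointwise, so $\|\Gamma(g)\|_r\le Ce^{-t/4}$. Finally,
$\pi(\Gamma(g,g^{2r-1}))\le4r\,\pi(g^{2r-2}\Gamma(g))$. By H\"older's inequality,
$-\frac d{dt}\|g\|_{2r}^2\le8r\|\Gamma(g)\|_r$. Integrate from $t$ to $\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sparse}]
Take $r=\lfloor N/2\rfloor$ in Lemma~\ref{Lr}. Since $|\Omega|\le n^N$, we have
$\|\cdot\|_\infty\le n^2\|\cdot\|_{2r}$, and the first statement follows.

Now let $p\to0$, and let $D(s_0)=1-\eps$. Then $1\le s_0\le C\log n$. Fix $x$. For
$s\in[s_0,s_0+1]$ put $h=\mu_s/\pi$, $g=\log(1+h)$ and $\mathcal H(s)=\pi((1+h)g)$. Note
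that $\mu_s(g)\le\mathcal H\le\mu_s(g)+\log2$ and $-\mathcal H'=\pi(\Gamma(h,g))$.

Write $\mu_s$ as a Poisson mixture of the laws $P_x^k$, and extend each path by one step.
For adjacent $y,y'$ this gives $\mu_s(y')\ge n^{-7}(\mu_s(y)-|\Omega|^{-1})$, where the
subtracted term covers all $k\ge n^5$. So $|\nabla_\sigma g|\le7\log n$, and comparing
terms gives $\mu_s(\Gamma(g))\le-C\mathcal H'\log n$. By Lemma~\ref{curv} and
\eqref{calculus},
\[ \Var_{\mu_s}g\le2se^{200ps}\mu_s(\Gamma(g))\le-n^{o(1)}\mathcal H'. \]
Since $\dtv(\mu_s,\pi)\le1-\eps$, we have $\mu_s(h\le2/\eps)\ge\eps/2$. Chebyshev's
inequality now gives $\mathcal H\le C_\eps+n^{o(1)}\sqrt{-\mathcal H'}$. So
$(1/\mathcal H)'\ge n^{-o(1)}$ as long as $\mathcal H\ge2C_\eps$, and therefore
$\mathcal H(s_0+1)\le n^{o(1)}$.

Let $s=s_0+1$ and $r=\lceil\mathcal H(s)/\eps\rceil$. Then $\mu_s(h>e^{2r})\le\eps/2$, and
$h\mathbf 1\{h\le e^{2r}\}$ has norm at most $e$ in the dual of $L^{2r}(\pi)$. By
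Lemma~\ref{Lr}, $|\mu_{s+t}(f)-\pi(f)|\le\eps+C\sqrt r\,e^{-t/8}$ whenever $|f|\le1$. This
is at most $2\eps$ for some $t=o(\log n)$, uniformly in $x$.
\end{proof}

\section{A Harnack inequality}\label{s:harnack}

From now on $p\ge\delta$, and the positive constants $C$ and $c_0,c_1,c_2$ depend on
$\delta$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every fixed $k$. Call
$y$ \emph{good} if $\|B(y)\|_\op\le\theta n$, where $\theta=\theta(\delta)$ is sufficiently
small. By Lemma~\ref{drift}(iii) there is a constant $u_*$ such that, for each $u\ge u_*$,
the state $X_u$ is good except with negligible probability.

The valid switches through a cell correspond to the arcs, or to the non-arcs, between two
sets of at least $\delta n$ vertices. Hence, at a good digraph or within a bounded number
of switches of one,
\begin{equation}\label{many}
\text{every cell lies in at least $c_0n^2$ valid switches,}
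\end{equation}
where $c_0$ does not depend on $\theta$.

\begin{lemma}\label{harnack}
There is a constant $u_0$ with the following property. For every fixed $k$ there is
$K=n^{o(1)}$ such that
\[ \mu_u(\cE)\le K\mu_u(\cE+\sigma)+n^{-k} \]
for all $x$, all $u\ge u_0$, all switches $\sigma$, and all sets $\cE$ of digraphs at which
$\sigma$ is valid.
\end{lemma}

\begin{proof}
Give each rectangle an independent Poisson clock of rate $1/\lambda$. When a clock rings,
perform the valid switch on that rectangle if there is one. This constructs $X$. Rings on
cell-disjoint rectangles commute. Any two lines, and in particular any cell, lie in
rectangles of bounded total rate. We may assume that $\mu_u(\cE)\ge n^{-k}$. We will modify
trajectories ending in $\cE$ to obtain trajectories ending in $\cE+\sigma$.

\emph{Step 1: clearing the end of the trajectory.} Let $b=1/\log n$. Let $\cE'$ be the event
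that $X_u\in\cE$ and no ring in $[u-b,u]$ has a cell in $\sigma$. Join two rings in
$[u-2b,u]$ if they share a cell, and let $\mathcal K$ be the union of the components that
have a cell in $\sigma$. Comparison with a branching process gives
$\Pp(|\mathcal K|\ge M)\le(Cb)^M$. Take $M=\lceil2k\log n/\log\log n\rceil$. Given all other
rings and the ordered list of rectangles in $\mathcal K$, the times of the rings in
$\mathcal K$ are uniform order statistics and do not affect $X_u$. Hence
\begin{equation}\label{clear}
\Pp(\cE')\ge2^{-M}\bigl(\mu_u(\cE)-(Cb)^M\bigr)\ge n^{-o(1)}\mu_u(\cE).
\end{equation}

\emph{Step 2: a time at which most switches are harmless.} For $0<t\le u-1$ let
$\phi_t(y)=\Pp(\cE'\mid X_t=y)$, and let $\nu_t=\mu_t\phi_t/\Pp(\cE')$ be the law of $X_t$
given $\cE'$. We have $\partial_t\mu_t=L\mu_t$ and $\partial_t\phi_t=-L\phi_t$. With
$\Psi(r)=r\log r-r+1$, it follows that
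\[ \frac d{dt}\,\nu_t\Bigl(\log\frac{\phi_t}{\mu_t}\Bigr)=\frac1\lambda\sum_y\nu_t(y)\sum_{\tau\text{ valid}}
\Bigl[\Psi\Bigl(\frac{\phi_t(y+\tau)}{\phi_t(y)}\Bigr)+\Psi\Bigl(\frac{\mu_t(y+\tau)}{\mu_t(y)}\Bigr)\Bigr]. \]
Also $\log\Pp(\cE')\le\nu_t(\log\phi_t)\le0$ and
$0\le-\nu_t(\log\mu_t)\le\log|\Omega|-\log\Pp(\cE')$. So the integral of the right hand side
over $t$ is at most $2n^2$. Call $(y,\tau)$ \emph{rough} if one of the two ratios lies
outside $[\frac12,2]$. Let $t_0$ be a large constant and take $u_0\ge u_*+t_0+1$. We can fix
$t\in[u-1-t_0,u-1]$ such that
\begin{equation}\label{rough}
\sum_y\nu_t(y)\,\#\{\tau:(y,\tau)\text{ is rough}\}\le Cn^4/t_0 .
\end{equation}

\emph{Step 3: frames.} Let $w_1,\dots,w_4$ be the lines of $\sigma$ in cyclic order, with
indices taken modulo $4$. A \emph{frame} consists of lines $\alpha_a,\beta_a$ perpendicular
to $w_a$ and $\gamma_a$ parallel to $w_a$, for $a=1,\dots,4$, such that all sixteen labels
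are distinct. Let $\rho_a$ be the switch on $w_aw_{a+1}\alpha_{a+1}\beta_a$ that agrees with
$\sigma$ on the cell $w_aw_{a+1}$. Let $\tau_a$ be the switch on $w_a\alpha_a\gamma_a\beta_a$
that agrees with $\rho_{a-1}$ on $w_a\alpha_a$, and hence with $\rho_a$ on $w_a\beta_a$. Then
\begin{equation}\label{frame}
\sigma+\sum_a\tau_a=\zeta+\sum_a\rho_a,
\end{equation}
where $\zeta$ is a cycle on the twelve lines
$\alpha_1\gamma_1\beta_1\alpha_2\gamma_2\beta_2\cdots\beta_4$. The \emph{cells of the frame}
are the twelve cells of $\zeta$ and the eight cells $w_a\alpha_a,w_a\beta_a$. The frame is
\emph{admissible} at $z$ if $\zeta$ and every $\tau_a$ are valid at $z$. This prescribes the
entries of $z$ in the twenty cells.

A good $z$ has at least $c_1n^{12}$ admissible frames. Indeed, up to $O(n^{11})$ their number
is the trace of a product of twelve copies of $z$, $\bar z$ or their transposes, interleaved
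with projections onto sets of at least $\delta n$ coordinates. Replacing $z$ by $pJ$ and
$\bar z$ by $qJ$ changes this trace by $O(\theta n^{12})$, and the result is at least
$\delta^{20}n^{12}$.

Dissect $\zeta$ by the chords from $\alpha_1$. By Lemma~\ref{chords}, for an admissible frame
we can pass from $z$ to $z+\zeta$ by five switches. Call the frame \emph{smooth} at $z$ if
none of these steps is rough. In that case $\mu_t(z+\zeta)\ge2^{-5}\mu_t(z)$. If instead
$(y,\tau)$ is the first rough step, then $\nu_t(z)\le4^5\nu_t(y)$. Each $(y,\tau)$ arises in
this way from $O(n^8)$ choices of frame and $z$. By \eqref{rough}, the $\nu_t$-expected number
of admissible frames that are not smooth is at most $Cn^{12}/t_0$. So, if $t_0$ is large
enough, the set $\mathcal Z$ of digraphs with at least $c_1n^{12}/2$ smooth frames has
$\nu_t(\mathcal Z)\ge1/2$.

\emph{Step 4: many frames can be used.} Say that a frame is \emph{used} if it is smooth at
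$X_t$ and, during $(t,u]$, each $\tau_a$ rings exactly once and no other ring has a cell in the
frame. Let $Z$ be the number of used frames. Condition on $X_t=z\in\mathcal Z$. Then
$\E Z\ge c_2n^4$.

We apply \eqref{bblm} to $Z$ as a function of the numbers of rings of the rectangles. Let
$\mathcal R$ be the set of rectangles that ring in the original process or in its independent
copy. Except with negligible probability, no two lines lie in more than $\log n$ members of
$\mathcal R$. In that case there are $O(n^4\log^4n)$ frames with
$\tau_1,\dots,\tau_4\in\mathcal R$. Each of them has a cell in $O(\log n)$ members of
$\mathcal R$, and $O(n^3\log^4n)$ of them have a cell in any given rectangle. So the sum of
squares in \eqref{bblm} is $O(n^7\log^9n)$. It is always polynomially bounded. Hence
$\|Z-\E Z\|_r\le C_rn^{3.6}$ for each $r$, and $Z\ge c_2n^4/2$ except with negligible
probability. Removing the conditioning,
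\begin{equation}\label{used}
\E[Z\mathbf 1_{\cE'}]\ge\tfrac15c_2n^4\,\Pp(\cE').
\end{equation}

\emph{Step 5: the exchange.} For a frame $F$ that is admissible at $z$, let $\Pi(z,F)$ be the
probability that all of the following hold: no ring in $(t,u]$ has a cell in $F$; no ring in
$[u-b,u]$ has a cell in $\sigma$; and the clocks take $z+\sum\tau_a$ at time $t$ into $\cE$ at
time $u$. Adding one ring for each $\tau_a$ shows that
\[ \E[Z\mathbf 1_{\cE'}]=\Bigl(\frac{u-t}\lambda\Bigr)^4\sum_z\ \sum_{F\text{ smooth at }z}\mu_t(z)\Pi(z,F). \]
Suppose instead that we start from $z+\zeta$ at time $t$, and add one ring for each $\rho_a$ in
$[u-b,u]$. The other rings have the same effect as before, and every $\rho_a$ is valid when it
rings. By \eqref{frame} the trajectory ends in $\cE+\sigma$. The new trajectory determines the
$\rho_a$, since they are its only rings in $[u-b,u]$ with a cell in $\sigma$. So it determines
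$F$ apart from $\gamma_1,\dots,\gamma_4$, and $F$ then determines $z$. Therefore
\[ n^4\mu_u(\cE+\sigma)\ge\Bigl(\frac b\lambda\Bigr)^4\sum_z\ \sum_{F\text{ smooth at }z}\mu_t(z+\zeta)\Pi(z,F)
\ge2^{-5}\Bigl(\frac b{t_0+1}\Bigr)^4\E[Z\mathbf 1_{\cE'}]. \]
Combining this with \eqref{used} and \eqref{clear} completes the proof.
\end{proof}

\section{The decay of gradients}\label{s:decay}

For a linear function $f$, the value of $\Gamma(f)$ depends on which switches are valid. We
replace $\Gamma$ by a form without this dependence.

Let $\sigma$ be a switch. A \emph{repair} $\rho$ of $\sigma$ assigns a new row and a new column
to each cell of $\sigma$, so that all twelve labels are distinct. Each cell of $\sigma$ spans a
rectangle with its new lines. These four rectangles are cell-disjoint, and their sixteen cells
are the \emph{cells of $\rho$}. A cell $e$ of $\sigma$ is \emph{wrong} at $y$ if
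$y_e+\sigma_e\notin\{0,1\}$. The repair is \emph{admissible} at $y$ if the rectangle of each
wrong cell carries a valid switch. Performing these switches gives a digraph $y_\rho$ at which
$\sigma$ is valid. Define $U_\sigma f(y)$ to be the average of $\nabla_\sigma f(y_\rho)$ over
admissible $\rho$, or $0$ if there are none. Wherever \eqref{many} holds there are $\Theta(n^8)$
admissible repairs.

For a vector $V$ indexed by all switches, let $\|V\|^2=n^2\E_\sigma V_\sigma^2$ with $\sigma$
uniform. Put $Q(f)=\|Uf\|^2$. If $\sigma$ is valid then $U_\sigma f=\nabla_\sigma f$, so
\begin{equation}\label{GQ}
\Gamma(f)\le CQ(f)\qquad\text{everywhere.}
\end{equation}
A matrix is \emph{centred} if its diagonal and its line sums vanish. For any matrix $M$ let
$\partial M=(\ip M\sigma)_\sigma$, so that $\|\partial M\|\le C\|M\|_F$. If $f=\ip\vartheta\cdot$
then $Uf=\partial\vartheta$ wherever \eqref{many} holds.

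For a set $W$ of lines, let $F_W(y)$ be the set of digraphs reachable from $y$ by switches within
$W$. Let $\osc_W(f)$ be the oscillation of $f$ on $F_W(y)$. Let $h_W$ be the maximum of
$|\nabla_\sigma\nabla_\tau f(z)|$ over $z\in F_W(y)$ and switches $\sigma,\tau$ within $W$ that are
valid at $z$ and share at most one line. An \emph{$m$-window} is a set of $m$ rows and $m$
columns. Fix a large absolute constant $m$, let $W'$ be a uniformly random $m$-window, and define
\[ \eta^2=\eta(f,y)^2=n^2\,\E_{W'}h_{W'}^2+Q(f)/n. \]

\subsection{Local linearity}

\begin{lemma}\label{linear}
For any $f$ and any good $y$ there is a centred matrix $\vartheta$ with $\|\vartheta\|_F^2\le Q(f)$
such that $g=f-\ip\vartheta\cdot$ satisfies
\[ n^2\,\E_W\osc_W(g)^2\le C\eta^2, \]
where $W$ is a uniformly random $8$-window.
\end{lemma}

\begin{proof}
For a set $V$ of at most $20$ lines put $h(V)^2=\E[h_{W'}^2\mid W'\supseteq V]$. We first show that
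if $z\in F_V(y)$, and $\sigma$ lies within $V$ and is valid at $z$, then
\begin{equation}\label{base}
|\nabla_\sigma f(z)-U_\sigma f(y)|\le Ch(V).
\end{equation}
Let $\rho$ be an admissible repair. The difference $y_\rho-z$ is a sum of cell-disjoint cycles of
bounded total length, none containing a cell of $\sigma$. Through each of their cells, perform a
switch that is valid at $z$ and whose other two lines are new, with all new labels distinct. What
remains is a sum of cell-disjoint valid cycles of the form $v_1a_1b_1v_2a_2b_2\cdots$, where the
$a_i,b_i$ are new lines. Cut off each quadrilateral $b_{i-1}v_ia_ib_i$, and dissect the polygon
$b_1b_2\cdots$ by the chords from $b_1$. By Lemma~\ref{chords} we obtain a path of bounded length
from $z$ to $y_\rho$.

Each switch on this path shares at most one line with $\sigma$. So $\sigma$ stays valid, and
$|\nabla_\sigma f(z)-\nabla_\sigma f(y_\rho)|\le Ch_{W'}$ for any window $W'$ containing all the lines
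used. By \eqref{many}, a positive proportion of all choices of $\rho$ and of the new lines is
allowed. Averaging over these choices proves \eqref{base}.

Next take rows $i,k,k'$ and columns $j,l$ with distinct labels, and let $V$ be this set of lines. We
have $\sigma(i,k';j,l)=\sigma(i,k;j,l)+\sigma(k,k';j,l)$. Using switches with new lines, we can set
the six cells so that the two switches on the right can be performed in succession. Apply
\eqref{base} to all three switches and average over the new lines. This gives
\[ |U_{\sigma(i,k';j,l)}f-U_{\sigma(i,k;j,l)}f-U_{\sigma(k,k';j,l)}f|\le Ch(V) \]
at $y$. The same holds with rows and columns exchanged.

Write $U_{ij}^{k'l'}=U_{\sigma(i,k';j,l')}f(y)$. Let $\vartheta_{ij}$ be its average over the allowed
$k',l'$, with $\vartheta_{ii}=0$. Then $\|\vartheta\|_F^2\le Q(f)$. If $i,j,k,l,k',l'$ are distinct,
three applications of the last inequality give
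\[ U_{\sigma(i,k;j,l)}f=U^{k'l'}_{ij}-U^{k'l'}_{il}-U^{k'l'}_{kj}+U^{k'l'}_{kl}+\text{error}, \]
where the error has mean square $O(\E h_{W'}^2)$ over the six labels. Now average over $k',l'$. The
pairs $(k',l')$ that occur in the definition of $\vartheta_{ij}$ but meet $\{k,l\}$ form a proportion
$O(1/n)$. By Cauchy--Schwarz they contribute $O(Q(f)/n)$ to the squared norm. Hence
$\|Uf-\partial\vartheta\|\le C\eta$. Projecting $\vartheta$ orthogonally onto the centred matrices does
not change $\partial\vartheta$ or increase $\|\vartheta\|_F$.

Finally, each element of $F_W(y)$ is reached from $y$ by a bounded number of switches within $W$. By
\eqref{base},
$\osc_W(g)\le Ch(W)+C\sum_{\sigma\text{ within }W}|U_\sigma f(y)-\ip\vartheta\sigma|$. Take the mean
square over $W$.
\end{proof}

For centred $a$, Lemma~\ref{drift}(i) gives
\[ L\ip a\cdot=-\ip a\cdot+r_a,\qquad r_a=\lambda^{-1}\ip a{E-BB^TB}. \]

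\begin{lemma}\label{local}
At a good $y$, with $\vartheta$ as in Lemma~\ref{linear}, the following hold.
\begin{enumerate}
\item $\|Uf-\partial\vartheta\|\le C\eta$ and $Q(f)\le C\Gamma(f)+C\eta^2$.
\item $\|Ur_a\|\le C(n^{-2}\|B\|_\op^2+n^{-1})\|a\|_F$ for every centred $a$.
\item $\|LUf-ULf-Uf\|\le C\eta+Cn^{-2}\|B\|_\op^2\,Q(f)^{1/2}$.
\item The vector with entries $\lambda^{-1}\sum_{\tau\sim\sigma\text{ valid}}|\nabla_\tau U_\sigma f|$ has
norm at most $C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=\ell+g$ with $\ell=\ip\vartheta\cdot$.

(i) The first bound was proved above. With \eqref{GQ} it gives $\Gamma(g)\le C\eta^2$, so it remains to
show that $\|\vartheta\|_F^2\le C\Gamma(\ell)$. We have
\[ 4\lambda\Gamma(\ell)=\sum_{i,j,k,l}y_{ij}\bar y_{il}y_{kl}\bar y_{kj}
(\vartheta_{ij}-\vartheta_{il}+\vartheta_{kl}-\vartheta_{kj})^2 . \]
By \eqref{many} the square terms add up to at least $c_0n^2\|\vartheta\|_F^2$. Let $M$ and $\bar M$ be the
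entrywise products of $\vartheta$ with $y$ and $\bar y$. Each cross term is the trace of a product with two
factors from $\{M,\bar M\}$ and two from $\{y,\bar y\}$, some transposed. Replacing $y$ by $pJ$ and $\bar y$
by $qJ$ costs $O(\theta n^2\|\vartheta\|_F^2)$. After this replacement, opposite cells contribute squares.
Cells in a common row contribute a positive multiple of
$-\ip{M\mathbf 1}{\bar M\mathbf 1}=|M\mathbf 1|^2$, and similarly for columns. The claim follows as $\theta$
is small.

(ii) For an admissible repair $\rho$, let $\Sigma$ be the sum of $|a_{ij}|$ over the cells for which $i$ or $j$
is one of the twelve labels. Over random $\sigma$ and $\rho$, the mean square of $\Sigma$ is $O(\|a\|_F^2)$.
Since $y_\rho-y$ has a bounded number of nonzero entries and $|B_{ij}|\le1$,
\[ \nabla_\sigma\ip a{BB^TB}(y_\rho)=\ip{aB^TB+Ba^TB+BB^Ta}{\sigma}+O(\Sigma), \]
with $B=B(y)$ on the right. The explicit formula for $E$ gives
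$|\nabla_\sigma\ip aE|\le Cn\sum_{e\in\sigma}|a_e|+C\Sigma$. Take mean squares and divide by $\lambda^2$.

(iii) We have $LU\ell=0$ at $y$ and $UL\ell=-U\ell+Ur_\vartheta$. By (i) and (ii) it suffices to show that
$\|LUg-ULg\|\le C\eta$. Fix $\sigma$, and let $Z(y)$ be the number of admissible repairs. Expand
$LU_\sigma g-U_\sigma Lg$ as a sum over pairs $(\rho,\tau)$, where $\tau$ is the switch coming from $L$. Let $V$
be the set of all lines of $\sigma$, $\rho$ and $\tau$, and let $v=|V|-4$. We claim that each pair contributes
$O(n^{-v}\osc_V(g))$.

If $\tau$ has a cell in $\rho$ then $v\le10$, and each term has coefficient $O(\lambda^{-1}n^{-8})$, as required.
Otherwise $\tau$ commutes with $\sigma$ and with the repair. The terms of the pair then vanish unless $\rho$ is
admissible and $\tau$ is valid, in which case they combine to
\[ \lambda^{-1}\bigl(Z(y+\tau)^{-1}-Z(y)^{-1}\bigr)\nabla_\sigma g(y_\rho+\tau). \]
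Now $|Z(y+\tau)-Z(y)|$ is at most the number of repairs that have a cell in $\tau$. If $\tau$ shares no line with
$\sigma$, this number is $O(n^6)$ and $v\le12$. If it does share a line, the number is $O(n^7)$ and $v\le11$. The
claim follows in both cases.

Each $V$ arises from $O(1)$ pairs, and lies in a random $8$-window containing $\sigma$ with probability
$\Theta(n^{-v})$. Hence
\[ |LU_\sigma g-U_\sigma Lg|\le C\,\E[\osc_W(g)\mid W\text{ contains }\sigma], \]
and Lemma~\ref{linear} completes the proof.

(iv) We have $\nabla_\tau U_\sigma f=\nabla_\tau U_\sigma g$. Bound $U_\sigma g(y)$ and $U_\sigma g(y+\tau)$
separately. Each pair $(\rho,\tau)$ has $v\le10$ and coefficient $O(n^{-10})$, so we conclude as in (iii).
\end{proof}

\subsection{The gradient estimate}

Recall that $f_u=S_{s-u}f$. Put $\cQ(u)=\mu_u(Q(f_u))$ and $H(u)=\mu_u(\Hess(f_u))$.

\begin{proposition}\label{decay}
Let $u_0$ be a large enough constant. Suppose that $\|f\|_\infty\le n^5$ and $u_0\le u\le u'\le s\le n^{40}$. Up to
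negligible additive errors:
\begin{enumerate}
\item $\cQ(u)\le Ce^{-2(u'-u)}\cQ(u')$;
\item $\int_u^{u'}\mu_v(\eta(f_v,\cdot)^2)\,dv\le Cn^{-1/6}\cQ(u')$;
\item $\Var_{\mu_s}f\le C\cQ(s)$;
\item $\cQ(s-b)\le C_b\Var_{\mu_s}f$ for fixed $b\in(0,1]$, if $s-b\ge u_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit negligible terms. These include all contributions from digraphs that are not good.

Apply Lemma~\ref{harnack} to level sets, a bounded number of times. For any $m$-window $W'$ and any nonnegative
polynomially bounded function $\psi$, this gives
\[ \sum_y\mu_u(y)\sum_{z\in F_{W'}(y)}\psi(z)\le n^{o(1)}\mu_u(\psi). \]
Two switches that share at most one line involve at least seven lines, so they lie in a random $W'$ with
probability $O(n^{-7})$. Hence
\begin{equation}\label{eta}
\mu_u(\eta^2)\le n^{2-7+o(1)}\lambda^2H+\cQ/n\le n^{-2/3}H+\cQ/n .
\end{equation}
By convexity $LQ(f)\ge2\ip{Uf}{LUf}$, so $\cQ'\ge2\mu_u(\ip{Uf_u}{LUf_u-ULf_u})$. We use Lemma~\ref{local}(iii),
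Lemma~\ref{drift}(iii), the bound $2\eta\sqrt Q\le n^{-1/12}Q+n^{1/12}\eta^2$, and \eqref{eta}. Together with
Lemma~\ref{bochner}, they give
\[ \cQ'\ge\bigl(2-Ce^{-2u}-Cn^{-1/12}\bigr)\cQ-Cn^{-7/12}H,\qquad G'\ge\tfrac12H-24G. \]
Let $\mathcal L=\cQ+n^{-1/2}G$. By \eqref{GQ} we have $\cQ\le\mathcal L\le2\cQ$ and
\[ \mathcal L'\ge\bigl(2-Ce^{-2u}-Cn^{-1/12}\bigr)\mathcal L+\tfrac14n^{-1/2}H. \]
Choose $u_0$ so that the bracket is at least $1$. Integrating gives (i), because
$e^{-(2-Cn^{-1/12})t}\le Ce^{-2t}$ up to a negligible error. It also gives
$\int_u^{u'}(\mathcal L+\frac14n^{-1/2}H)\le\mathcal L(u')$, and then (ii) follows from \eqref{eta}.

For (iii) use $\Var_{\mu_s}f=2\int_0^sG$. For $v\ge u_0$ apply \eqref{GQ} and (i), and for $v\le u_0$ note that
$G(v)\le e^{24u_0}G(u_0)$.

For (iv), choose $v\in[s-b/2,s]$ with $G(v)\le b^{-1}\Var_{\mu_s}f$. The inequality for $G'$ then gives
$\int_{s-b}^{s-b/2}H\le C_b\Var_{\mu_s}f$. By Lemma~\ref{local}(i) and \eqref{eta}, $\cQ\le C(G+H)$. So
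$\cQ\le C_b\Var_{\mu_s}f$ at some point of $[s-b,s-b/2]$, and we apply (i).
\end{proof}

We record two consequences, again up to negligible errors. For $u_0\le u\le s-1$,
\begin{equation}\label{vardecay}
\Var_{\mu_u}f_u\le C\cQ(u)\le Ce^{-2(s-u)}\Var_{\mu_s}f.
\end{equation}
Also $(Lf)^2\le2N\Gamma(f)$, so \eqref{calculus} with $u=u_0$ gives
\begin{equation}\label{speed}
\Bigl|\frac d{ds}\mu_s(f)\Bigr|\le Cne^{-s}(\Var_{\mu_s}f)^{1/2}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:dense}]
By \eqref{greenhill}, $D(n^{40})$ is negligible. Integrate \eqref{speed} from $s$ to $n^{40}$ with $|f|\le1$. For
$s\le u_0+1$ the claim is trivial.
\end{proof}

\section{The limit profile}\label{s:profile}

Let $B_0=B(x)$. The solution of $\dot m=-m-\lambda^{-1}mm^Tm$ with $m_0=B_0$ is
\[ m_u=e^{-u}B_0\bigl(I+(1-e^{-2u})\lambda^{-1}B_0^TB_0\bigr)^{-1/2}, \]
as can be checked on each singular value. Let $m_*=\lim_{u\to\infty}e^um_u$. Then
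\[ \|m_*\|_F=\kappa\sqrt\lambda,\qquad\|e^u\dot m_u+m_*\|_F\le Cne^{-2u},\qquad\text{where }\kappa=\kappa(x). \]

\begin{lemma}\label{mean}
For fixed $u$ we have $\|e^u\mu_u(LB)+m_*\|_F\le Cne^{-2u}+o(n)$.
\end{lemma}

\begin{proof}
Let $M_u=B(X_u)-m_u$. By Lemma~\ref{drift}(i) its drift is
\[ -M-\lambda^{-1}(BB^TB-mm^Tm)+\lambda^{-1}E, \]
and $\|E\|_F/\lambda=O(\sqrt n)$. Telescoping gives
\[ \|BB^TB-mm^Tm\|_4\le3n^2\|M\|_4,\qquad\|BB^TB-mm^Tm\|_F\le3n^2\|M\|_\op. \]
The errors in \eqref{taylor}, summed over all switches and divided by $\lambda$, are
$O(n^2+n\|M\|_F^2)=O(n^3)$. So $\frac d{du}\E\|M\|_4^4\le C\E\|M\|_4^4+Cn^{7/2}$. As $M_0=0$, we get
$\E\|M_u\|_\op=o(n)$ on bounded time intervals. Hence $\frac d{du}\E M=-\E M+o(n)$ in Frobenius norm. It follows
that $\E M_u$ and $\mu_u(LB)-\dot m_u=\frac d{du}\E M_u$ are both $o(n)$.
\end{proof}

The matrix $\mu_u(LB)$ is centred, so $m_*$ is within $o(n)$ of the space of centred matrices. Let $a$ be its
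projection onto this space, scaled to have norm $1$. Define
\[ Y(y)=\ip ay/\sqrt{pq},\qquad z=z(s)=\kappa ne^{-s}. \]
By Proposition~\ref{decay}(iii), $\Var_{\mu_u}Y\le C$ for $u_0\le u\le n^{40}$, and hence $\Var_\pi Y\le C$. By symmetry
under relabelling of the vertices, $\pi(Y)=0$.

\begin{lemma}\label{ode}
Let $s-\log n$ be bounded. Uniformly over $f$ with $\|f\|_\infty\le n^2$ and $\Var_{\mu_s}f=O(1)$,
\[ \frac d{ds}\mu_s(f)=-z\Cov_{\mu_s}(f,Y)+o(1). \]
Moreover $\Var_{\mu_s}Y=1+o(1)$.
\end{lemma}

\begin{proof}
Fix $b\in(0,1]$ and let $V_u=e^{s-u}Uf_u(X_u)$. Write $\|\cdot\|_2$ for $(\E\|\cdot\|^2)^{1/2}$. By
Proposition~\ref{decay}, $\|V_u\|_2\le C_b$ for $u_0\le u\le s-b$. Applying part (ii) of that proposition on each of
$O(\log n)$ unit intervals gives
\begin{equation}\label{etaint}
\int_{u_0}^{s-b}e^{s-v}\mu_v(\eta^2)^{1/2}\,dv=o(1).
\end{equation}
The drift of $V_v$ is $A_v=e^{s-v}(LUf_v-ULf_v-Uf_v)(X_v)$. By Lemma~\ref{local}(iii) and Lemma~\ref{drift}(iii),
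\begin{equation}\label{mart}
\int_u^{s-b}\|A_v\|_2\,dv\le Ce^{-2u}+o(1).
\end{equation}
Choose $u'\in[s-2,s-1]$ with $\mu_{u'}(\eta^2)=o(1)$. By Lemma~\ref{local}(i) there is a deterministic centred matrix
$\bar\vartheta$, of bounded norm, with $\|\E V_{u'}-\partial\bar\vartheta\|=o(1)$. By \eqref{mart},
\begin{equation}\label{meanV}
\|\E V_u-\partial\bar\vartheta\|=o(1)\qquad(s/2\le u\le s-b).
\end{equation}
We will express both sides of the lemma in terms of $\bar\vartheta$.

\emph{The derivative.} Let $u\ge u_0$ be a constant. Apply \eqref{vardecay}, with final time $u'$, to each coordinate of
$V_{u'}$. This shows that $\|\E[V_{u'}\mid X_u]-\E V_{u'}\|_2=o(1)$. With \eqref{mart} we obtain
$\|V_u-\partial\bar\vartheta\|_2\le Ce^{-2u}+o(1)$. Since $U_\sigma=\nabla_\sigma$ for valid $\sigma$, \eqref{calculus}
gives
\[ \frac d{ds}\mu_s(f)=\frac{e^{u-s}}\lambda\,\E\sum_{\sigma\text{ valid}}V_{u,\sigma}
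=e^{u-s}\Bigl(\ip{\bar\vartheta}{\mu_u(LB)}+O(ne^{-2u})+o(n)\Bigr). \]
Now use Lemma~\ref{mean} and $ne^{-s}=O(1)$. The total error is $O(e^{-u})+o(1)$, and $u$ is arbitrary. So
\begin{equation}\label{deriv}
\frac d{ds}\mu_s(f)=-e^{-s}\ip{\bar\vartheta}{m_*}+o(1)=-z\sqrt{pq}\,\ip{\bar\vartheta}a+o(1).
\end{equation}

\emph{The covariance.} Let $\ell=\ip a\cdot$. Then
\[ \frac d{du}\Cov_{\mu_u}(f_u,\ell)=-\Cov_{\mu_u}(f_u,\ell)+\Cov_{\mu_u}(f_u,r_a)+2\mu_u(\Gamma(f_u,\ell)). \]
For $u\ge s/2$ we have $\Var_{\mu_u}r_a=o(1)$, by Lemma~\ref{local}(ii) and Proposition~\ref{decay}(iii). Also
$\Gamma(\ell)\le C$ and $\int_0^sG=O(1)$. Therefore
\begin{equation}\label{cov}
\Cov_{\mu_s}(f,\ell)=\int_{3s/4}^{s-b}\frac{e^{2(u-s)}}\lambda\sum_\sigma\ip a\sigma\,
\E\bigl[V_{u,\sigma}\mathbf 1\{\sigma\text{ valid at }X_u\}\bigr]\,du+O(\sqrt b)+o(1).
\end{equation}
The indicator equals $\prod_{\sigma_e=1}(q-B_e)\prod_{\sigma_e=-1}(p+B_e)$. This is $p^2q^2$ plus a bounded combination of
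the monomials $\chi_{\sigma,I}=\prod_{e\in I}B_e$. Here we number the cells of each switch, and $I$ is a nonempty subset of
$\{1,2,3,4\}$.

By Lemma~\ref{drift}(i), $LB_e=-B_e+O(n^{-1}\|B\|_\op+n^{-1})$. Switches containing two given cells have total rate
$O(1/n)$. So
\[ L\chi_{\sigma,I}=-|I|\chi_{\sigma,I}+O(n^{-1}\|B\|_\op+n^{-1}). \]
Consider the vector $R(u)=(\E[V_{u,\sigma}\chi_{\sigma,I}(X_u)])_\sigma$. Its derivative is $-|I|R(u)$ plus three errors.
The first comes from $A_u$, and is controlled by \eqref{mart}. The second comes from the last display, and is controlled by
Lemma~\ref{drift}(iii). The third comes from $\Gamma(U_\sigma f_u,\chi_{\sigma,I})$, and is controlled by
Lemma~\ref{local}(iv) and \eqref{etaint}. The norm of each has integral $o(1)$ over $[s/2,s-b]$. Hence $\|R(u)\|=o(1)$ on
$[3s/4,s-b]$, and we may replace the indicator in \eqref{cov} by $p^2q^2$.

For centred matrices $M,M'$, direct expansion gives
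\begin{equation}\label{iso}
\sum_\sigma\ip M\sigma\ip{M'}\sigma=2n^2\ip M{M'}+O(n\|M\|_F\|M'\|_F).
\end{equation}
Substitute \eqref{meanV} and \eqref{iso} into \eqref{cov}, and let $b\to0$. We obtain
\[ \Cov_{\mu_s}(f,\ell)=pq\ip{\bar\vartheta}a+o(1). \]
Comparison with \eqref{deriv} proves the first statement.

Finally take $f=\ell$. Then $\cQ(s)=O(1)$, so \eqref{mart} and \eqref{meanV} hold with $b=0$. Since
$\|\E V_s-\partial a\|=o(1)$, \eqref{iso} gives $\|\bar\vartheta-a\|_F=o(1)$. Thus $\Var_{\mu_s}\ell=pq+o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:profile}]
Note that $dz/ds=-z$. By Lemma~\ref{ode}, $\frac d{ds}\mu_s(Y)=-z+o(1)$ when $s-\log n$ is bounded. Later times are
controlled by \eqref{speed}. Since $\pi(Y)=0$, it follows that $\mu_s(Y)=z+o(1)$.

Fix $R>0$. For a function $\phi$ with $|\phi|\le1$, let
\[ \psi_s=\phi\,\mathbf 1\{|Y|\le R\}\,e^{-zY+z^2/2}. \]
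This is bounded, and Lemma~\ref{ode} gives
\[ \frac d{ds}\mu_s(\psi_s)=-z\,\mu_s\bigl(\psi_s\,(Y-z)\bigr)+\mu_s\bigl(\psi_s\,(zY-z^2)\bigr)+o(1)=o(1). \]
At time $s'=\log n+c'$, Proposition~\ref{p:dense} gives
$\mu_{s'}(\psi_{s'})=\pi(\phi\mathbf 1\{|Y|\le R\})+O_R(e^{-c'})+o(1)$. Integrate from $s$ to $s'$, and then let
$c'\to\infty$. As the errors are uniform in $\phi$, we conclude that
\begin{equation}\label{tilt}
\sum_{y:\,|Y(y)|\le R}\bigl|\mu_s(y)-e^{zY(y)-z^2/2}\,\pi(y)\bigr|=o(1).
\end{equation}
Under both $\mu_s$ and $\pi$, the event $|Y|>R$ has probability $O(R^{-2})$. This proves the second statement of the
proposition.

For the first, take any sequence of starting points. Pass to a subsequence along which $\kappa$ and $c$ converge, and along
which $Y$ converges in law under $\pi$ to some $Y_\infty$. Apply \eqref{tilt} at every bounded value of $s-\log n$, and let
$R\to\infty$. This gives $\E e^{zY_\infty}=e^{z^2/2}$ for all $z>0$, so $Y_\infty$ is standard normal. By \eqref{tilt} again,
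\[ \dtv(\mu_s,\pi)\to\tfrac12\E\bigl|e^{zY_\infty-z^2/2}-1\bigr|=2\Phi(z/2)-1, \]
where $z$ is the limit of $\kappa e^{-c}$.
\end{proof}

\section{An illustrative example}\label{s:example}

Fix $k\ge2$. Let $x$ be the disjoint union of $k$ complete digraphs with $n/k$ vertices each, so that $d=n/k-1$. The symmetric
matrix $x-\frac dnJ$ has the eigenvalue $d$ with multiplicity $k-1$, and its other eigenvalues are $0$ and $-1$. So $k-1$ of the
numbers $\xi_i^2$ tend to $1/(k-1)$, and the sum of the others tends to zero. Hence $\kappa(x)^2\to1-1/k$.

In contrast, $\kappa(x')\to1$ for any $x'\in\Omega_{n,d}$ whose second singular value is $o(n)$. By Lemma~\ref{drift}(ii) this
includes almost every $d$-regular digraph. Theorem~\ref{profile} shows that the chain reaches any given distance from $\pi$
sooner from $x$ than from $x'$, by
\[ \Bigl(\tfrac12\log\frac k{k-1}+o(1)\Bigr)T \]
steps. The reason is the cubic term in Lemma~\ref{drift}(i), which speeds up the early decay of large singular values. For $k=2$
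we have $\kappa(x)^2\to1/2$, so two disjoint complete digraphs form an asymptotically fastest starting point.

\end{document}
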